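# Christol's conjecture for hypergeometric series of height two

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1987 Christol asked whether ${}_3F_2(\frac19,\frac49,\frac59;\frac13,1;t)$ is the diagonal of a rational function. We prove that it is. More generally, a hypergeometric series with rational parameters is the diagonal of a rational function in three variables if and only if it is globally bounded and has height at most two. Christol's conjecture follows for every ${}_3F_2$ with rational parameters. For nonresonant series of any height we give a necessary and sufficient homological condition, and show that it follows from the generalized Hodge conjecture.

## 1. Introduction

The diagonal of $g=\sum g_{i_1\dots i_m}x_1^{i_1}\cdots x_m^{i_m}$ is $\operatorname{Diag}g=\sum_n g_{n\dots n}t^n$. Let $\mathcal D_m$ be the set of diagonals of functions $P/Q$ with $P,Q\in\mathbb Q[x_1,\dots,x_m]$ and $Q(0)\ne0$. Then $\mathcal D_m\subset\mathcal D_{m+1}$.

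A convergent series $f\in\mathbb Q[[t]]$ is *globally bounded* if $af(bt)\in\mathbb Z[[t]]$ for some positive integers $a,b$. Elements of $\mathcal D_m$ are globally bounded and satisfy linear differential equations over $\mathbb Q(t)$. Christol [C2, C3] conjectured that every series with these two properties lies in some $\mathcal D_m$.

The standard test cases are the hypergeometric series
$$F(t)=\sum_{n\ge0}\frac{(a_1)_n\cdots(a_q)_n}{(b_1)_n\cdots(b_q)_n}\,t^n,\qquad a_i,b_j\in\mathbb Q\setminus\mathbb Z_{\le0}.\tag{1}$$
The case $b_q=1$ is ${}_qF_{q-1}$. The *height* of $F$ is
$$h=\#\{j:b_j\in\mathbb Z\}-\#\{i:a_i\in\mathbb Z\}.$$
We call $F$ *nonresonant* if no $a_i-b_j$ is an integer.

### Previous results

Christol settled two extreme cases. In height one, globally bounded series are algebraic, by his criterion and that of Beukers and Heckman [BH]. If all $b_j$ are integers, one uses Hadamard products. As a first intermediate case he proposed [C2, §VII]
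$${}_3F_2\left(\tfrac19,\tfrac49,\tfrac59;\tfrac13,1;729t\right)=1+60t+20475t^2+\cdots\in\mathbb Z[[t]],\tag{2}$$
which has height two.

Bostan, Boukraa, Christol, Hassani and Maillard [BBCHM] listed about a hundred similar ${}_3F_2$ series as potential counterexamples. Abdelaziz, Koutschan and Maillard [AKM] showed that two of them, and a related one-parameter family, are diagonals. Bostan and Yurkevich [BY] extended these identities to larger explicit families and recorded (2) as open. I know of no later resolution of (2). For a recent discussion of the conjecture, see [Li].

### New results

**Theorem A.** *If the series (1) is globally bounded and $h\le2$, then $F\in\mathcal D_{h+1}$. Moreover, $F\in\mathcal D_3$ if and only if $F$ is globally bounded and $h\le2$.*

There is no restriction on $q$, and resonance is allowed.

**Corollary B.**

1. *Christol's series (2) lies in $\mathcal D_3$.*
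2. *Every globally bounded ${}_3F_2$ with rational parameters is a diagonal. This includes the whole ${}_3F_2$ list of [BBCHM].*
3. *Let $c_i,d_j$ be positive integers with $\sum c_i=\sum d_j$. If the ratios $\prod_{i=1}^{K}(c_in)!\big/\prod_{j=1}^{K+2}(d_jn)!$ are all integers, their generating series lies in $\mathcal D_3$.*

Say that a complex local system on a Zariski open subset of $\mathbb P^1$ *occurs in degree $d$* if, after shrinking that subset, it is a quotient of $H_d(X_t,\mathbb C)$ for a smooth projective family $X$. The fibres may be disconnected. These homology systems are semisimple and self-dual [D2], so it is equivalent to be a subquotient of $H^d(X_t,\mathbb C)$.

**Theorem C.** *Let $F$ be nonresonant and globally bounded, of height $h\ge1$. Let $\mathbb V$ be its hypergeometric local system, defined in §4. The following are equivalent:*

1. *$F\in\mathcal D_m$ for some $m$;*
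2. *$F\in\mathcal D_{h+1}$;*
3. *$\mathbb V$ occurs in degree $h-1$.*

*The generalized Hodge conjecture implies that these conditions always hold.*

The proofs establish existence and give no explicit rational function for (2). The general hypergeometric case of height at least three remains open.

### Method and credit

Parts of the argument resemble the treatment of Leray's formulas by Joiţa and Lárusson [JL]. There, an integral representation is transported by writing its cycle as a Leray tube. Passing to a relative cycle meets a cohomological obstruction, and the validity of the formula is characterized cohomologically. Similar steps appear here in §2, §5 and §6.

Lemma 1 is a variant of results of Furstenberg [Fu] and Denef–Lipshitz [DL]. Proposition 3 is a form of Christol's theorem on vanishing cycles [C1]. It does not apply to the usual double integral for a ${}_3F_2$ of height two, whose dimension is too large.

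The main new step replaces that integral by a period of an abelian scheme, constructed from all Galois conjugates of the equation. For factorial ratios, the link between integrality and Hodge numbers is due to Rodriguez Villegas [RV], who noted that height two should correspond to abelian varieties. Lower bounds for the number of variables in terms of monodromy appear in [HK], and §5 is related to the hypergeometric normal functions of [Ke].

Throughout, $\theta=t\,d/dt$, and $T$ denotes monodromy around $t=0$.

## 2. Diagonals as Leray residues

Let $\mathcal A_m$ be the set of Laurent series $s^{-e}(\operatorname{Diag}g)(s)$, where $e\ge0$ and $g\in\mathbb C[[x_1,\dots,x_m]]$ is algebraic. It is a $\mathbb C[s,s^{-1}]$-module containing $1$.

**Lemma 1.** *If $f\in\mathbb Q[[t]]$ and $f(s^M)\in\mathcal A_m$ for some $M\ge1$, then $f\in\mathcal D_{m+1}$.*

*Proof.* Write $s^ef(s^M)=\operatorname{Diag}g$. Algebraic power series form the henselization of $\mathbb C[x]_{(x)}$. By the local structure of étale maps, $g=S(x,\varphi(x))$. Here $S$ is rational and regular at $0$, $\varphi(0)=0$, and $P(x,\varphi)=0$ for a polynomial $P$ with $P_y(0,0)\ne0$. Put
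$$R(x,y)=y\,\frac{SP_y}{P}(x_1y,\dots,x_my,y).$$
This is regular at $0$, because $P(xy,y)/y$ is a polynomial with constant term $P_y(0,0)$. For $|z|\ll\varepsilon\ll1$, the residue theorem gives
$$\frac1{2\pi i}\int_{|y|=\varepsilon}R(z/y,y)\frac{dy}y=g(z).$$
Thus the $n$th coefficient of $f$ is the coefficient of $(x_1\cdots x_my^m)^{Mn+e}$ in $R$.

In each variable, an operation $\sum c_jz^j\mapsto\sum c_{an+b}z^n$ with $a\ge1$, $b\ge0$ preserves rational functions regular at $0$. To see this, shift the series and average over the $a$th roots of unity. Hence $f=\operatorname{Diag}(P_1/Q_1)$ for complex polynomials in $m+1$ variables with $Q_1(0)=1$.

The coefficients of $P_1,Q_1$ generate a finitely generated $\mathbb Q$-algebra, which has a homomorphism to a number field. Applying it preserves the identity, since $f$ has rational coefficients. Averaging the resulting rational function over the embeddings of that field gives one defined over $\mathbb Q$. ∎

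Let $s$ be a regular function on a smooth variety of dimension $d+1$. Call a point $o$ a *corner* if $s=x_0\cdots x_d$ in algebraic local coordinates centred at $o$. For $0<|\sigma|<\varepsilon^{d+1}$ and small $\varepsilon$, the fibre $s=\sigma$ contains the *vanishing torus*
$$\tau_o=\{|x_1|=\dots=|x_d|=\varepsilon,\ x_0=\sigma/(x_1\cdots x_d)\}.$$

**Lemma 2.** *Let $\eta$ be a rational $d$-form such that $s^e\eta$ is regular at the corner $o$ for some $e$. Then $\int_{\tau_o}\eta\in\mathcal A_{d+1}$.*

*Proof.* We may assume $e=0$. Write $ds\wedge\eta=g\,dx_0\wedge\dots\wedge dx_d$, where $g$ is an algebraic power series. On the fibre, $\eta$ is the Leray residue of $ds\wedge\eta/(s-\sigma)$.

In the complement of the fibre, the tube around $\tau_o$ is homologous to the torus $|x_0|=\dots=|x_d|=\varepsilon$. The residue formula and a geometric series give
$$2\pi i\int_{\tau_o}\eta=\int_{|x_j|=\varepsilon}\frac{g\,dx_0\cdots dx_d}{x_0\cdots x_d-\sigma}=(2\pi i)^{d+1}(\operatorname{Diag}g)(\sigma).\tag{3}$$
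∎

**Proposition 3.** *Suppose the local system $\mathbb V$ of solutions of a Fuchsian operator over $\mathbb C(t)$ occurs in degree $d$. Let $f\in\mathbb Q[[t]]$ be a solution lying in $(T^M-1)^d\mathbb V$ for every $M\ge1$. Then $f\in\mathcal D_{d+2}$.*

*Proof.* Multiply the family by a projective space if necessary, and take general hyperplane sections. By the Lefschetz hyperplane theorem, we may assume that the fibres have pure dimension $d$.

The surjection $H_d(X_t,\mathbb C)\to\mathbb V\subset\mathcal O^{\rm an}$ is integration of a holomorphic section $\omega$ of the de Rham bundle. All periods of $\omega$ solve a Fuchsian equation, so they have moderate growth. The Gauss–Manin connection is regular, and therefore $\omega$ is algebraic [D1].

Substitute $t=s^M$ with $M$ sufficiently divisible. By semistable reduction [KKMS], the family extends projectively over $s=0$, with smooth total space and a reduced simple normal crossings fibre $X_0$. By hypothesis, $f(s^M)=\int_\gamma\omega$ for some $\gamma\in(T^M-1)^dH_d(X_s,\mathbb C)$. We claim that
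$$(T^M-1)^dH_d(X_s,\mathbb C)\subset\operatorname{span}\{\tau_o:o\text{ a corner}\}.\tag{4}$$

Consider the spectral sequence of nearby cycles,
$$H^p(X_0,R^j\Psi\mathbb C)\Rightarrow H^{p+j}(X_s,\mathbb C).$$
In the local model $s=x_0\cdots x_l$, the Milnor fibre is homotopic to an $l$-torus, and monodromy is trivial on its cohomology. So $T^M$ acts trivially on each $R^j\Psi\mathbb C$. Also, $R^d\Psi\mathbb C$ is supported at the corners, with stalks $H^d(\tau_o)$.

A class in $H^d(X_s)$ vanishing on all $\tau_o$ therefore lies in the filtration step $p\ge1$. This step has $d$ graded pieces, so it is killed by $(T^M-1)^d$. Dualizing proves (4). For $d=1$, this is also immediate from the Picard–Lefschetz formula.

On the generic fibre of an affine neighbourhood of a corner, $\omega$ is represented by a regular $d$-form. This form has poles only along fibres. Lemma 2 now gives $f(s^M)\in\mathcal A_{d+1}$, and Lemma 1 finishes the proof. ∎

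## 3. Consequences of global boundedness

Let $\langle a\rangle\in(0,1]$ be the representative of $a$ modulo $\mathbb Z$. Replace the parameters in (1) by these representatives and cancel equal pairs. This leaves $\alpha_1,\dots,\alpha_r$ and $\beta_1,\dots,\beta_r$ with $\alpha_i\ne\beta_j$. Put
$$v_n=\frac{\prod(\alpha_i)_n}{\prod(\beta_j)_n},\qquad F_0=\sum v_nt^n,$$
$$A(X)=\prod(X+\alpha_i),\qquad B(X)=\prod(X+\beta_j).$$

Let $N\ge3$ be a common denominator of the $a_i,b_j$. Then
$$F=\sum R(n)v_nt^n,$$
where $R$ is a nonzero rational constant times a product of factors $(X+c)^{\pm1}$ with $c\in\frac1N\mathbb Z\setminus\mathbb Z_{\le0}$.

Call a pole of order $e$ at $X=-c$ *contiguous* in either of the following cases, where congruences are modulo $\mathbb Z$:

- $c>0$ and $e\le\#\{j:\beta_j\equiv c\}$;
- $c<0$ and $e\le\#\{i:\alpha_i\equiv c\}$.

If $F$ is nonresonant, all poles of $R$ are contiguous. This follows from $(a+1)_n/(a)_n=(n+a)/a$.

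For $k\in(\mathbb Z/N)^\times$ and $0<x<1$, define
$$Z_k(x)=\#\{i:\langle k\alpha_i\rangle\le x\}-\#\{j:\langle k\beta_j\rangle\le x\}.$$
This function is $0$ near $0$ and $h$ near $1$. For $x\notin\frac1N\mathbb Z$, counting each nonintegral parameter once gives
$$Z_k(x)+Z_{-k}(1-x)=h.\tag{5}$$
The valuation argument below is Christol's [C2].

**Lemma 4.** *Suppose $F$ is globally bounded.*

(a) *We have $0\le Z_k\le h$ for all $k$. No $\alpha_i$ equals $1$, and exactly $h$ of the $\beta_j$ do. If $h=0$, then $r=0$.*

(b) *Suppose $h\le2$ and $R$ has a noncontiguous pole at $-c$. Then $h=2$, the pole is simple, $c$ is congruent to no $\alpha_i$ or $\beta_j$, and $Z_k(\langle kc\rangle)=1$ for all $k$.*

*Proof.* Take a large prime $p$ with $pk\equiv1\pmod N$. For each of the finitely many relevant numbers $c$, put $m(c)=p\langle kc\rangle-c$. This is an integer in $[0,p-1]$. For $0\le n<p$, the valuation $\operatorname{ord}_p(n+c)$ is $1$ if $n=m(c)$ and $0$ otherwise. Hence
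$$\operatorname{ord}_pv_n=\#\{i:m(\alpha_i)<n\}-\#\{j:m(\beta_j)<n\}.$$

(a) Take $x\notin\frac1N\mathbb Z$ and $n=\lfloor px\rfloor$. For large $p$ we get $Z_k(x)=\operatorname{ord}_p(R(n)v_n)\ge0$. Equation (5) gives the upper bound, and right continuity covers the remaining $x$.

In particular $h\ge0$, which gives the assertions about parameters equal to $1$. If $h=0$, then $Z_1$ has no jumps, so $r=0$.

(b) Let $e$ be the order of the pole. Taking $n=m(c)$ gives $e\le z_k:=\operatorname{ord}_pv_{m(c)}$. If $c$ is an integer, then $z_k=h$ and the pole is contiguous. So $c\notin\mathbb Z$.

The number $z_k$ is the left limit of $Z_k$ at $\langle kc\rangle$ if $c>0$, and the right limit if $c<0$. Put
$$\nu=\operatorname{sgn}(c)\bigl(\#\{j:\beta_j\equiv c\}-\#\{i:\alpha_i\equiv c\}\bigr).$$
By (5), $2e\le z_k+z_{-k}=h+\nu$. Noncontiguity gives $\nu\le e-1$. These inequalities force $e=1$, $h=2$, $\nu=0$ and $z_k=1$. ∎

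**Lemma 5.** *Fix $m$. Let $\mathcal R$ be the set of $S\in\mathbb Q(X)$ such that $\sum_{n\ge n_0}S(n)v_nt^n\in\mathcal D_m$ for large $n_0$. If $\mathcal R\ne0$, then $\mathcal R$ contains every rational function whose finite poles are all contiguous.*

*Proof.* The vector space $\mathcal D_m$ contains the polynomials. It is stable under $\theta$, under multiplication by $t$, and under $f\mapsto(f-f(0))/t$. Thus $\mathcal R$ is a $\mathbb Q[X]$-module stable under
$$S\mapsto S(X+1)\frac{A(X)}{B(X)},\qquad S\mapsto S(X-1)\frac{B(X-1)}{A(X-1)}.$$

Let $P$ generate the nonzero ideal $\mathcal R\cap\mathbb Q[X]$. Then $P$ divides both $P(X+1)A(X)$ and $P(X-1)B(X-1)$. Suppose $P$ has roots, and let $z,z'$ be its rightmost and leftmost roots in one class modulo $\mathbb Z$. Then $A(z)=B(z'-1)=0$, contradicting $\alpha_i\not\equiv\beta_j$. So $1\in\mathcal R$.

Iterate each operation starting from $1$. The resulting numerators and denominators are coprime. By Bézout's identity, $\mathcal R$ contains $1/\prod_{l=0}^{n}B(X+l)$ and $1/\prod_{l=1}^{n}A(X-l)$ for all $n$. Partial fractions finish the proof. ∎

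In particular, $F\in\mathcal D_m$ implies $F_0\in\mathcal D_m$. The converse holds when $F$ is nonresonant.

## 4. The abelian scheme

From now on $F$ is globally bounded. If $h=0$, then $F$ is rational by Lemma 4, so assume $h\ge1$.

Let $\mathbb V$ be the local system on $U=\mathbb P^1\setminus\{0,1,\infty\}$ of solutions of the Fuchsian operator
$$L=B(\theta-1)-tA(\theta).$$
Define $\mathbb V_k$ in the same way from the parameters $\langle k\alpha_i\rangle,\langle k\beta_j\rangle$. We use two known results.

**Monodromy** (Levelt, Pochhammer; see [BH, §§2–3]). The system $\mathbb V$ is irreducible. In a suitable basis, the monodromy at $\infty$ and the inverse monodromy at $0$ are the companion matrices of $\prod(X-e^{2\pi i\alpha_j})$ and $\prod(X-e^{2\pi i\beta_j})$. The solutions invariant around $1$ form a space of dimension $r-1$, and they are holomorphic at $1$.

**Hodge numbers** (Fedorov [Fe, Theorem 1]). Order the parameters so that $\alpha_1\le\dots\le\alpha_r$. Then $\mathbb V$ underlies a polarizable complex variation of Hodge structure, unique up to a shift. Up to that shift, its $p$th Hodge number is the number of indices $i$ with
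$$i-1-\#\{j:\beta_j<\alpha_i\}=p.\tag{6}$$

Let $\zeta=e^{2\pi i/N}$.

**Proposition 6.** *For each $c\in\frac1N\mathbb Z$, there is a polarizable integral variation of Hodge structure $\Lambda_c$ on $U$, of weight $h-1$ and with an action of $\mathbb Z[\zeta]$, such that*
$$\Lambda_c\otimes\mathbb C=\bigoplus_{k\in(\mathbb Z/N)^\times}t^{kc}\,\mathbb V_k.$$
*The Hodge types in each summand are exactly $(p,h-1-p)$ for $0\le p\le h-1$.*

*Proof.* The companion matrices lie in $GL_r(\mathbb Z[\zeta])$, and twisting by $t^c$ multiplies them by powers of $\zeta$. This defines a local system $\Lambda_c$ with fibre $\mathbb Z[\zeta]^r$ and the stated complexification. Complex conjugation exchanges the summands $k$ and $-k$.

Split each upward jump of $Z_k$ into unit steps. The numbers (6) for $\mathbb V_k$ are the levels from which these steps start. By Lemma 4, $Z_k$ goes from $0$ to $h$ without leaving $[0,h]$. So these levels are exactly $0,\dots,h-1$. Twisting by the unitary system $t^{kc}$ does not change Hodge numbers.

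Choose a set $\Phi$ of representatives of $(\mathbb Z/N)^\times/\{\pm1\}$. Give each summand $k\in\Phi$ its variation with the stated types, and give the summand $-k$ the conjugate variation. This is a real variation of weight $w=h-1$ on $\Lambda_c\otimes\mathbb R$.

It remains to find a rational polarization. The flat, $\zeta$-invariant, $(-1)^w$-symmetric bilinear forms $\psi$ are defined by linear equations over $\mathbb Q$. Via $i^w\psi(x,\bar y)$, the real solutions correspond to families of flat Hermitian forms on the summands $k\in\Phi$. By Schur's lemma, each such Hermitian form is a real multiple of the polarization of that summand. The polarizations therefore form a nonempty open cone in the real solution space. This cone contains a rational point. ∎

Next we locate $F_0$ in $\mathbb V$. The series
$$y_\epsilon=\sum_n\frac{\prod(\alpha_i+\epsilon)_n}{\prod(\beta_j+\epsilon)_n}t^{n+\epsilon}$$
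satisfies $Ly_\epsilon=B(\epsilon-1)t^\epsilon=O(\epsilon^h)$ and $Ty_\epsilon=e^{2\pi i\epsilon}y_\epsilon$. The coefficient $y$ of $\epsilon^{h-1}$ therefore solves $Ly=0$, and
$$(T^M-1)^{h-1}y=(2\pi iM)^{h-1}F_0.\tag{7}$$
Proposition 3 now gives the implication
$$\mathbb V\text{ occurs in degree }h-1\quad\Longrightarrow\quad F_0\in\mathcal D_{h+1}.\tag{8}$$

If $h=1$, the monodromy of $\Lambda_0$ preserves a lattice and a definite form, so it is finite. Thus $\mathbb V$ occurs in degree $0$.

If $h=2$, we use the following theorem [D2, II, 4.4.3], which rests on Borel's algebraicity theorem:

> On a smooth complex algebraic variety, every polarizable torsion-free integral variation of type $\{(-1,0),(0,-1)\}$ is the first homology of an abelian scheme.

Applied to the Tate twist $\Lambda_0(1)$, it shows that $\mathbb V$ occurs in degree $1$.

Hence **$F_0\in\mathcal D_{h+1}$ whenever $h\le2$**. This already answers Christol's question.

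**Example.** For (2), take $N=9$. List the conjugated parameters in increasing order, writing $+$ for upper and $-$ for lower parameters.

| $k$ | upper | lower | order | Hodge numbers |
|---|---|---|---|---|
| 1 | $\frac19,\frac49,\frac59$ | $\frac13,1,1$ | $+-++--$ | $(2,1)$ |
| 2 | $\frac19,\frac29,\frac89$ | $\frac23,1,1$ | $++-+--$ | $(1,2)$ |
| 4 | $\frac29,\frac49,\frac79$ | $\frac13,1,1$ | $+-++--$ | $(2,1)$ |

The other three systems are the complex conjugates of these. So Christol's series is a combination of periods of nine-dimensional abelian varieties with an action of $\mathbb Z[e^{2\pi i/9}]$.

## 5. The resonant case

By Lemmas 4 and 5 and partial fractions, the first assertion of Theorem A reduces to the following statement.

**Proposition 7.** *Let $h=2$. Suppose $c\in\frac1N\mathbb Z$ is congruent to no $\alpha_i$ or $\beta_j$, and $Z_k(\langle kc\rangle)=1$ for all $k$. Then*
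$$G=\sum_n\frac{v_n}{n+c}t^n\in\mathcal D_3.$$

Since $\theta(t^cG)=t^cF_0$, the function $t^cG$ is, up to a constant, an integral over a relative two-cycle swept out by vanishing cycles. We show that the integrand is exact off a divisor, so that the integral reduces to the boundary.

*Proof.* Let $J\to U$ be the abelian scheme with first homology $\Lambda_c(1)$. Let $\mathbb E$ be its first rational cohomology, and let $j:U\to\mathbb P^1$ be the inclusion.

We use the following results of Zucker [Z, §§7, 13–15]. They apply to polarizable real variations of weight one with quasi-unipotent local monodromy, and hence to their complex summands.

- The group $H^1(U,\mathbb E)$ has a functorial mixed Hodge structure. For a family of varieties, it is compatible with the Leray spectral sequence.
- Restriction to the punctured discs around the missing points is a morphism of mixed Hodge structures, the targets being determined by the local variations. Its kernel $H^1(\mathbb P^1,j_*\mathbb E)$ is pure of weight two.
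- The Hodge filtration is computed by the logarithmic de Rham complex of the extension with residues in $[0,1)$. The associated spectral sequence degenerates at $E_1$.

**Step 1: $H^1(\mathbb P^1,j_*\mathbb E)$ has type $(1,1)$.**

Fix $k$. Let $x\in(0,1)$ be rational and different from all $\langle k\alpha_i\rangle,\langle k\beta_i\rangle$. Give $\mathbb E_x=(t^x\mathbb V_k)^\vee$ its variation of types $(1,0),(0,1)$.

There are no local invariants at $0$ or $\infty$. Hence $H^1(U,\mathbb E_x)$ has dimension $r$, the other cohomology groups on $U$ vanish, and we have an exact sequence
$$0\to H^1(\mathbb P^1,j_*\mathbb E_x)\to H^1(U,\mathbb E_x)\to H^1(\Delta_1^*,\mathbb E_x)\to0.$$
Here $\Delta_1^*$ is a punctured disc at $1$. The last term has dimension one, and its Hodge filtration is independent of $x$. So the first term also has dimension one. Let its type be $(p(x),2-p(x))$, with $p(x)\in\{0,1,2\}$.

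Let $\mathcal E_x$ be the extension with residues in $[0,1)$, and let $\mathcal F_x$ be its Hodge subbundle. Degeneration gives
$$\dim\operatorname{Gr}_F^2H^1(U,\mathbb E_x)=\chi\bigl(\mathcal F_x\otimes\Omega^1(\log\{0,1,\infty\})\bigr),$$
$$\dim\operatorname{Gr}_F^0H^1(U,\mathbb E_x)=-\chi(\mathcal E_x/\mathcal F_x).$$
Subtracting and applying Riemann–Roch, we get $p(x)=\deg\mathcal E_x+\text{const}$, with a constant independent of $x$.

The residue eigenvalues are the fractional parts $\{x-k\beta_i\}$ at $0$ and $\{k\alpha_i-x\}$ at $\infty$. Those at $1$ do not depend on $x$. Their total is $Z_k(x)+\text{const}$, and it equals $-\deg\mathcal E_x$. Thus $p(x)+Z_k(x)$ is constant.

Since $Z_k$ takes both values $0$ and $2$, while $0\le p(x)\le2$, this constant is $2$. Hence $p(\langle kc\rangle)=1$. Summing over $k$ proves Step 1.

**Step 2: the obstruction class.**

As in Proposition 3, the projection $H_1(J_t,\mathbb C)\to t^c\mathbb V$ is integration of an algebraic de Rham class $\omega$. Let
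$$\xi=\left[\frac{dt}t\otimes\omega\right]\in H^1(U,\mathbb E_{\mathbb C}).$$

The cohomology of the punctured discs at $0$ and $\infty$ is zero. At $1$ it is dual to the space of invariant cycles $\gamma$, and $\xi$ pairs with $\gamma$ as $\oint(\int_\gamma\omega)\,dt/t$. This vanishes because invariant solutions are holomorphic at $1$.

So $\xi\in H^1(\mathbb P^1,j_*\mathbb E_{\mathbb C})$. By Step 1, it is a complex linear combination of rational classes of type $(1,1)$.

**Step 3: the obstruction vanishes off a divisor.**

Cut $J$ by general hyperplanes. This gives a smooth projective family of curves $\pi:C\to U'$ over an affine open $U'\subset U$, with $H_1(C_t)\to H_1(J_t)$ surjective. The maps
$$H^1(U,\mathbb E)\to H^1(U',R^1\pi_*\mathbb Q)\to H^2(C,\mathbb Q)$$
are morphisms of mixed Hodge structures.

Let $\bar C$ be a smooth projective compactification of the surface $C$. Then $H^2(\bar C)$ surjects onto $W_2H^2(C)$, and Hodge classes lift by semisimplicity. By the Lefschetz $(1,1)$ theorem, the image of $\xi$ is a combination of divisor classes. It therefore vanishes on a dense affine open $Y\subset C$.

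On $Y$, represent $\omega$ by a regular one-form $\tilde\omega$. The image of $\xi$ is the class of $\frac{dt}t\wedge\tilde\omega$. By Grothendieck's algebraic de Rham theorem,
$$\frac{dt}t\wedge\tilde\omega=d\eta$$
for a regular one-form $\eta$ on $Y$. For any continuously varying cycle $\gamma_t\subset Y_t$, Stokes' theorem gives
$$\theta\int_{\gamma_t}\eta=\int_{\gamma_t}\tilde\omega.\tag{9}$$

**Step 4: residues at the nodes.**

Put $t=s^M$. Choose $M$ divisible by $N$ so that $C$ has a semistable model at $s=0$. By Puiseux's theorem, we may also arrange that the finitely many points of the generic fibre of $C\setminus Y$ are defined over $\mathbb C((s))$.

These points extend to formal sections of the model. No section passes through a node, since $s=x_0x_1$ would then vanish to order at least two along it. So near each node $o$, the form $\eta$ has poles only on $s=0$, and the small circle $\tau_o$ lies in $Y$.

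The operator $T^M$ fixes $t^c$. By (7) and (4), there are constants $\lambda_o$ with
$$t^cF_0=\sum_o\lambda_o\int_{\tau_o}\tilde\omega.$$
By (9), $t^cG$ differs by a constant from $\sum\lambda_o\int_{\tau_o}\eta$, which lies in $\mathcal A_2$ by Lemma 2. Since $t^c$ is an integral power of $s$, we get $G(s^M)\in\mathcal A_2$. Lemma 1 gives $G\in\mathcal D_3$. ∎

## 6. The converse and arbitrary height

**Proposition 8.** *Let $h\ge1$ and $F_0\in\mathcal D_{n+1}$. Then $\mathbb V$ occurs in degree $h-1$, and $h\le n$.*

We use the standard theory of admissible variations of mixed Hodge structure [SZ, Sa]:

- They form an abelian tensor category. After shrinking the base, it contains the cohomology of any algebraic family.
- Global flat sections form a constant subvariation. This is the theorem of the fixed part.
- Passing to the limit at $0$ is an exact tensor functor $\psi$ to mixed Hodge structures.
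- Restriction from the limit cohomology of a family to the cohomology of a Milnor fibre is a morphism of mixed Hodge structures.

*Proof.* Since $\mathbb V$ is irreducible and nontrivial, $F_0$ is not rational. So $n\ge1$. Write $F_0=\operatorname{Diag}(P/Q)$ and put
$$Y_t=\{x_0\cdots x_n=t,\ Q\ne0\},\qquad \mathbb H_t=H^n_c(Y_t,\mathbb Q)=H_n(Y_t,\mathbb Q)(-n).$$
By (3), $F_0$ is a period over the vanishing torus $\tau$ at the origin. The Milnor fibre there has $H^n=\mathbb Q(-n)$. So $\tau$ is a rational class of type $(0,0)$ in $\psi\mathbb H$, and it is fixed by $T$.

Let $\mathbb K\subset\mathbb H$ be the smallest subvariation containing $\tau$. For an admissible variation $\mathbb S$, let $\operatorname{Hom}(\mathbb K,\mathbb S)$ denote the homomorphisms of local systems. By the fixed part theorem, evaluation
$$\operatorname{Hom}(\mathbb K,\mathbb S)\to\psi\mathbb S,\qquad u\mapsto u(\tau),\tag{10}$$
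is a morphism of mixed Hodge structures. Let $I$ be its kernel. The morphism of variations $\mathbb K\to I^\vee\otimes\mathbb S$ kills $\tau$, so it is zero by minimality. Hence (10) is injective.

First take $\mathbb S=\operatorname{Gr}^W\mathbb K$, which is semisimple. Every simple quotient of the local system $\mathbb K$ embeds in $\mathbb S$, so no such quotient kills $\tau$. Thus $\tau$ generates $\mathbb K$ under monodromy. Integration therefore maps $\mathbb K_{\mathbb C}$ onto the span of the branches of $F_0$, which is $\mathbb V$.

Now take $\mathbb S=\Lambda_0\otimes\mathbb Q$. On each $\mathbb V_k$, the eigenvalue $1$ of $T$ has a single Jordan block, of size $h$. So the $T$-invariants lie in the image of $(\log T_{\rm unip})^{h-1}$. This image has type $(0,0)$, because the logarithm has type $(-1,-1)$ and all Hodge types of $\psi\mathbb S$ lie in $[0,h-1]^2$.

By injectivity of (10), every $u:\mathbb K\to\mathbb S$ is therefore a morphism of variations. By strictness, its image is a quotient of $\operatorname{Gr}^W_{h-1}\mathbb K$. The map $\mathbb K_{\mathbb C}\to\mathbb V\subset\mathbb S_{\mathbb C}$ is a complex combination of such $u$. Hence $\mathbb V$ is a subquotient of $\operatorname{Gr}^W_{h-1}\mathbb H_{\mathbb C}$, and the type $(h-1,0)$ occurs there.

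Choose a smooth projective compactification of the generic $Y_t$ with simple normal crossings boundary. Then $\operatorname{Gr}^W_wH^n_c(Y_t)$ is a subquotient of $H^w$ of the disjoint union of the closed strata of codimension $n-w$ [D2]. So $\mathbb V$ occurs in degree $h-1$, and $h-1\le n$.

If $h-1=n$, the compactification would have a nonzero holomorphic $n$-form. This is impossible because $Y_t$ is rational. ∎

**Proof of Theorem A.** The first assertion was proved in §§4–5. Conversely, if $F\in\mathcal D_3$, then $F$ is globally bounded, and $F_0\in\mathcal D_3$ by Lemma 5. Proposition 8 gives $h\le2$. ∎

**Proof of Corollary B.** Rescaling $t$ by a rational number preserves $\mathcal D_m$. This gives part 1. It also gives part 3, because $(cn)!=c^{cn}\prod_{j=1}^c(j/c)_n$ shows that the series has height two.

For part 2, terminating series are polynomials. A nonterminating ${}_3F_2$ has height at most three. If $h\le2$, apply Theorem A. If $h=3$, the series is nonresonant and
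$$F_0=\operatorname{Diag}\prod_{i=1}^3(1-x_i)^{-\alpha_i}.$$
Lemmas 1 and 5 then give $F\in\mathcal D_4$. ∎

**Proof of Theorem C.** The equivalences follow from Lemma 5, implication (8) and Proposition 8.

For the last assertion, we use the generalized Hodge conjecture in its Gysin form (see [D2, III, 8.2.8]):

> Let $X$ be smooth and projective. A rational Hodge substructure of $H^{w+2m}(X)$ whose types $(p,p')$ satisfy $p,p'\ge m$ lies in the Gysin image of $H^w(\Gamma)(-m)$, for some smooth projective $\Gamma\to X$ of dimension $\dim X-m$.

The system $\mathbb V$ is irreducible and rigid, and its local eigenvalues are $N$th roots of unity. By Katz [Ka, Theorem 8.4.1], it is the eigenspace of a faithful character of $\mu_N$ in the top weight part of the middle compactly supported cohomology of a smooth family. That top weight part embeds in the cohomology of a smooth compactification.

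Put $E=\mathbb Q(\zeta)$ and $\Lambda=\Lambda_0\otimes\mathbb Q$. We obtain a rational variation $\mathbb G$ with an $E$-action which is a summand of the cohomology of a smooth projective family $X_t$. As an $E$-local system, it is isomorphic to $\Lambda$.

The polarizable Hodge structure $H=\operatorname{Hom}_E(\mathbb G,\Lambda)$ is one-dimensional over $E$, so it is of CM type. Every such structure is, up to a Tate twist, a summand of the cohomology of a CM abelian variety $J_0$ [DMOS]. Evaluation $\mathbb G\otimes H\to\Lambda$ is surjective. By semisimplicity,
$$\Lambda(-m)\subset H^{h-1+2m}(X_t\times J_0,\mathbb Q)$$
for some integer $m$. Since $\Lambda$ contains the type $(h-1,0)$, we have $m\ge0$.

Choose $t_0$ transcendental over a countable field of definition of these varieties. The conjecture provides $\Gamma\to X_{t_0}\times J_0$ whose Gysin image contains $\Lambda_{t_0}(-m)$. Because $t_0$ is generic, this map spreads out to a smooth projective family over a base that is smooth over the $t$-line. Restrict it to a curve through the given point that is étale over the $t$-line.

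The inclusion of flat subspaces persists near $t_0$. After shrinking, the curve is finite étale over an open subset of the $t$-line, and we regard the family as one over that subset. Its Gysin image is a local subsystem containing $\Lambda(-m)$. Thus $\mathbb V$ occurs in degree $h-1$. ∎

## References

[AKM] Y. Abdelaziz, C. Koutschan, J.-M. Maillard, *On Christol's conjecture*, J. Phys. A 53 (2020), 205201.

[BBCHM] A. Bostan, S. Boukraa, G. Christol, S. Hassani, J.-M. Maillard, *Ising n-fold integrals as diagonals of rational functions and integrality of series expansions*, J. Phys. A 46 (2013), 185202; long version, arXiv:1211.6031.

[BH] F. Beukers, G. Heckman, *Monodromy for the hypergeometric function ${}_nF_{n-1}$*, Invent. Math. 95 (1989), 325–354.

[BY] A. Bostan, S. Yurkevich, *On a class of hypergeometric diagonals*, Proc. Amer. Math. Soc. 150 (2022), 1071–1087.

[C1] G. Christol, *Diagonales de fractions rationnelles et équations de Picard–Fuchs*, Groupe d'étude d'analyse ultramétrique 12 (1984/85).

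[C2] G. Christol, *Fonctions hypergéométriques bornées*, ibid. 14 (1986/87), exp. 8.

[C3] G. Christol, *Globally bounded solutions of differential equations*, Lecture Notes in Math. 1434 (1990), 45–64.

[D1] P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163, 1970.

[D2] P. Deligne, *Théorie de Hodge II, III*, Publ. Math. IHÉS 40 (1971), 5–57; 44 (1974), 5–77.

[DL] J. Denef, L. Lipshitz, *Algebraic power series and diagonals*, J. Number Theory 26 (1987), 46–67.

[DMOS] P. Deligne, J. Milne, A. Ogus, K. Shih, *Hodge Cycles, Motives, and Shimura Varieties*, Lecture Notes in Math. 900, 1982.

[Fe] R. Fedorov, *Variations of Hodge structures for hypergeometric differential operators and parabolic Higgs bundles*, Int. Math. Res. Not. (2018); arXiv:1505.01704.

[Fu] H. Furstenberg, *Algebraic functions over finite fields*, J. Algebra 7 (1967), 271–277.

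[HK] A. Harder, J. Kramer-Miller, *On the diagonal and Hadamard grades of hypergeometric functions*, preprint, 2025.

[JL] C. Joiţa, F. Lárusson, *The third Cauchy–Fantappiè formula of Leray*, arXiv preprint, January 2002.

[Ka] N. Katz, *Rigid Local Systems*, Ann. of Math. Studies 139, 1996.

[Ke] M. Kerr, *Three vignettes on hypergeometric normal functions*, arXiv:2602.04128.

[KKMS] G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, *Toroidal Embeddings I*, Lecture Notes in Math. 339, 1973.

[Li] D. Litt, *Irrationality and differential equations: the work of Calegari, Dimitrov, and Tang*, arXiv:2611.31507.

[RV] F. Rodriguez Villegas, *Mixed Hodge numbers and factorial ratios*, arXiv:1907.02722.

[Sa] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990), 221–333.

[SZ] J. Steenbrink, S. Zucker, *Variation of mixed Hodge structure I*, Invent. Math. 80 (1985), 489–542.

[Z] S. Zucker, *Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincaré metric*, Ann. of Math. 109 (1979), 415–476.
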